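\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Long}{\mathrm{Long}}
\newcommand{\Fast}{\mathrm{Fast}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\Ridge}{\mathrm{Ridge}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Gravitational allocation for the two-dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

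\begin{abstract}
Regard the particles of a two-dimensional Coulomb gas as unit masses in a neutralizing background, and let each point of the plane slide along the resulting force field. We consider every inverse temperature $\beta>0$ and every infinite-volume limit of the gas, including the infinite Ginibre ensemble. We show that the basins of this flow are bounded, have equal areas, and cover almost all of the plane. The basin of a typical point has diameter greater than $R$ with probability $\exp(-\Theta(R(\log R)^{3/2}))$, and a typical point lies farther than $R$ from its sink with probability $\exp(-\Theta(R^{4/3}))$. The first rate is the one found by Nazarov, Sodin and Volberg for the zeros of the Gaussian entire function. The second is not: for Gaussian zeros the exponent is $8/5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{allocation} divides space into cells of equal volume, one for each point of a point process. Sodin and Tsirelson \cite{ST} proposed taking as cells the basins of attraction of the force field generated by the points. Nazarov, Sodin and Volberg \cite{NSV} carried this out for the zeros of the Gaussian entire function and determined the tails of the basins. The construction, now called \emph{gravitational allocation}, has since been analyzed for Poisson points in dimension $d\ge3$ \cite{CPPR1,CPPR2} and for independent uniform points on the sphere \cite{HPZ}.

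In this paper, we study it for the two-dimensional Coulomb gas, or one-component plasma. For $\beta>0$, this is the random vector $X=(X_1,\dots,X_N)\in\C^N$ whose density is proportional to
\begin{equation}\label{eq:W}
W(X):=\prod_{i<l}|X_i-X_l|^\beta\prod_{i=1}^Ne^{-\beta|X_i|^2/2}.
\end{equation}
The particles fill the disk of radius $\sqrt N$ with density $1/\pi$. For $\beta=2$ they are the eigenvalues of a complex Ginibre matrix.

Sodin, Wennman and Yakir \cite{SWY} constructed the stationary force field for a class of processes that includes the infinite Ginibre ensemble. The associated partition is discussed for general stationary processes in \cite[Section 4.3.4]{LR}. However, we know of no earlier proof that the basins of the Coulomb gas are bounded, and of no estimate for their size, at any temperature. The arguments of \cite{NSV,CPPR1} rely on the exact or approximate independence of distant regions, and those of \cite{NSV} also use a stationary potential. Neither tool is at hand here. The interaction in \eqref{eq:W} has long range, and the fluctuations of the potential grow with the system \cite{LLZ}.

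We prove that gravitational allocation works for every $\beta>0$, and we find the order of the logarithm of its two basic tail probabilities. Section \ref{sec:results} compares the results and the methods with earlier work.

\subsection{Outline}
The results are stated in Section \ref{sec:results}. Sections \ref{sec:upper} and \ref{sec:lower} prove upper and lower bounds for the finite gas, uniformly in $N$. Section \ref{sec:infinite} passes to infinite volume. Auxiliary estimates are proved in Appendix \ref{sec:app}.

\subsection{Notation}
Positive constants $c,C,R_0$ depend only on $\beta$ and may change from line to line. We always take $R\ge R_0$, and we set $s:=\min\{1,\beta\}$. The open disk with center $z$ and radius $r$ is $D(z,r)$, and the \emph{bulk} is $D(0,\sqrt N/2)$. Lebesgue measure is written $|\cdot|$, and $\ii$ is the imaginary unit. For $x\in\C^k$, let $V(x):=\prod_{i<l}|x_i-x_l|$. The configuration obtained from $X$ by moving the particles $X_I=(X_i)_{i\in I}$ to positions $y$ is $X^{I\to y}$. The $k$-point correlation function of the gas is $\rho_k$.

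For an entire function $g$, put $|g(z)|_*:=|g(z)|e^{-|z|^2/2}$ and $U_g:=\log|g|_*$. For fixed $z$, the function $U_g+\frac12|\cdot-z|^2$ is the logarithm of the modulus of an entire function. Consequently,
\begin{equation}\label{eq:submean}
U_g(z)\le (U_g*\kappa)(z)+\frac{r^2}2,\qquad e^{tU_g(z)}\le \frac{e^{tr^2/2}}{\pi r^2}\int_{D(z,r)}e^{tU_g}
\end{equation}
for $t>0$ and every radial probability measure $\kappa$ on $\overline{D(0,r)}$. Likewise, Cauchy's estimate gives $|g'(z)|_*\le 2\sup_{D(z,1)}|g|_*$ when $g(z)=0$.

The \emph{$k$ slots} of an annulus of width $d$ are obtained by cutting it into $2k$ concentric annuli of equal width and keeping every second one. Points $t_1,\dots,t_k$ taken from the respective slots satisfy $|t_l-t_{l'}|\ge|l-l'|d/(2k)$. Since $(l-1)!(k-l)!\ge(k/6)^{k-1}$, any points with this spacing obey
\begin{equation}\label{eq:spread}
\prod_{l'\ne l}|t_l-t_{l'}|\ge(d/12)^{k-1},\qquad 1\le l\le k.
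\end{equation}

\section{Main results}\label{sec:results}

An \emph{infinite-volume Coulomb gas} is a point process $\Lambda$ that is a limit in law of $\sum_i\delta_{X_i}$, in the vague topology, along some sequence $N\to\infty$. Such limits exist \cite{AS,Th}. For $\beta=2$ the only one is the infinite Ginibre ensemble.

Fix a smooth, non-increasing, compactly supported function $\chi$ on $[0,\infty)$ that equals $1$ near $0$. The \emph{force} at $z\notin\Lambda$ is
\begin{equation}\label{eq:force}
F(z):=\lim_{r\to\infty}\sum_{\lambda\in\Lambda}\chi\Big(\frac{|\lambda-z|}{r}\Big)\frac{\lambda-z}{|\lambda-z|^2}.
\end{equation}
A \emph{gradient curve} is a solution of $\dot z=F(z)$. The \emph{basin} $\mathcal B(\lambda)$ consists of $\lambda$ and all points whose gradient curve ends at $\lambda$. For $z\in\mathcal B(\lambda)$, we call $T(z):=\lambda$ the \emph{sink} of $z$. These definitions commute with the isometries of the plane.

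\begin{theorem}[Partition]\label{thm:partition}
Let $\beta>0$, and let $\Lambda$ be an infinite-volume Coulomb gas. Almost surely, the limit \eqref{eq:force} exists locally uniformly off $\Lambda$ and does not depend on $\chi$. Moreover, almost surely, every basin is a bounded connected open set of area $\pi$, and the basins cover $\C$ up to a set of measure zero.
\end{theorem}

In the next two theorems, $z_0\in\C$ is arbitrary, and $\xi$ is uniformly distributed on $D(z_0,1)$ and independent of $\Lambda$.

\begin{theorem}[Diameter of a basin]\label{thm:diam}
For $R\ge R_0$,
\[
e^{-CR(\log R)^{3/2}}\le\P\big(\diam\mathcal B(T(\xi))>R\big)\le e^{-cR(\log R)^{3/2}}.
\]
The upper bound holds even for the event that some basin meeting $D(z_0,1)$ has diameter greater than $R$.
\end{theorem}

\begin{theorem}[Distance to the sink]\label{thm:sink}
For $R\ge R_0$,
\[
e^{-CR^{4/3}}\le\P\big(|\xi-T(\xi)|>R\big)\le e^{-cR^{4/3}}.
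\]
\end{theorem}

When $\Lambda$ is translation invariant, $\xi$ may be replaced by a fixed point. This applies to the Ginibre ensemble; see \cite{Le} for translation invariance at general $\beta$. Our proofs do not use invariance.

The theorems rest on estimates for the finite gas. There we set
\begin{equation}\label{eq:defs}
f(z):=\prod_{i=1}^N(z-X_i),\quad U:=U_f,\quad G(z):=\frac{f'(z)}{f(z)}-\bar z,\quad F:=-\nabla U=-\overline G.
\end{equation}
Let $\Long(z_0,R)$ be the event that some gradient curve meets both $D(z_0,1)$ and the complement of $\overline{D(z_0,R)}$. Let $\Fast(z_0,R)$ be the event that some gradient curve started in $D(z_0,1)$ leaves $\overline{D(z_0,R)}$ in time less than $R^{4/3}$.

\begin{theorem}[Long and fast curves in the finite gas]\label{thm:finite}
Suppose that $R\ge R_0$ and that $D(z_0,60R)$ lies in the bulk. Then
\begin{enumerate}
\item[(i)] $e^{-CR(\log R)^{3/2}}\le\P(\Long(z_0,R))\le e^{-cR(\log R)^{3/2}}$;
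\item[(ii)] $\P(\Fast(z_0,R))\le e^{-cR^{4/3}}$.
\end{enumerate}
\end{theorem}

For the zeros of the Gaussian entire function, \cite{NSV} proves the bounds of Theorem \ref{thm:diam}, and those of Theorem \ref{thm:sink} with $R^{8/5}$ in place of $R^{4/3}$. The difference has a simple explanation. The flow expands area at rate $2$. A curve that travels a distance $R$ while the potential drops by $M$ needs time about $R^2/M$, so it carries area about $e^{-R^2/M}$. For Gaussian zeros such a drop has probability about $e^{-RM^{3/2}}$. In the Coulomb gas, moving $M$ particles a distance $R$ tilts the potential by $M$, at a cost of only $e^{-M^2}$. Balancing $M^2$ against $R^2/M$ gives $R^{4/3}$.

We take several ideas from earlier work. The reduction of a long curve to many points of small force follows \cite{NSV}, and the use of Liouville's theorem follows \cite{NSV,CPPR1}. Lemmas \ref{lem:rho}--\ref{lem:cluster} are instances of isotropic averaging, as developed by Thoma \cite{Th}. Lagrange polynomials were brought to the positive-temperature gas by Ameur \cite{Am}, and localized versions appear in \cite{AR}; Lemma \ref{lem:lagrange} is a form of this method for minors. In Lemma \ref{lem:force} we separate the nearby poles of $f'/f$ from a background with controlled derivatives, as is done in the study of pairing between roots and critical points (see, e.g., \cite{OW}). The main new ingredients are a volume estimate that replaces independence (Lemma \ref{lem:volume}) and the interpolation construction of Section \ref{sec:lower}.

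\section{Proof of the upper bounds}\label{sec:upper}

Throughout Sections \ref{sec:upper} and \ref{sec:lower}, we use the notation \eqref{eq:defs} and assume that $D(z_0,60R)$ lies in the bulk.

\subsection{Heuristic overview}
The potential varies by more than $R^{0.6}$ across $D(z_0,R)$ only with negligible probability. Along a long gradient curve, the force must therefore be polynomially small most of the time. Such a curve passes through about $R/\sqrt{\log R}$ well-separated disks of radius about $\sqrt{\log R}$. If one of these disks contains too few particles, or a tight cluster, we pay $e^{-c\log^2R}$ for it. Otherwise, about $\log R$ particles must be tuned, each to polynomial precision, to keep the force small. This again costs $e^{-c\log^2R}$. The difficulty is to show that these costs multiply although the disks are not independent.

\subsection{Minors of Lagrange polynomials}
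Define
\[
L_i(z):=\frac{f(z)}{f'(X_i)(z-X_i)}\,e^{(|X_i|^2-|z|^2)/2}.
\]
For a $k$-element set $I$ of indices and distinct points $\ba=(a_1,\dots,a_k)$, let $L_I(\ba):=|\det(L_i(a_l))_{i\in I,\,l\le k}|$. Factoring $f/\prod_{i\in I}(z-X_i)$ out of the matrix leaves the Lagrange basis for the nodes $X_I$, whose determinant at $\ba$ has modulus $V(\ba)/V(X_I)$. Hence
\begin{equation}\label{eq:minor}
L_I(\ba)=\left(\frac{W(X^{I\to\ba})}{W(X)}\right)^{1/\beta}=\frac{V(\ba)V(X_I)\prod_l|f(a_l)|_*}{\prod_{i\in I}|f'(X_i)|_*\prod_{i\in I}\prod_l|a_l-X_i|}.
\end{equation}

\begin{lemma}\label{lem:lagrange}
In the following statements, $I$ ranges over the $k$-element sets of indices.
\begin{enumerate}
\item[(i)] For deterministic $\ba$ and measurable $h\ge0$,
\[
\E\Big(\sum_IL_I(\ba)\prod_{i\in I}h(X_i)\Big)^s\le\frac1{k!}\Big(C\int h^s\Big)^k.
\]
\item[(ii)] Let $b_1,\dots,b_k$ be points of the bulk at mutual distances at least $10$, and put $Q_\bb(z):=\sum_le^{-|z-b_l|^2/4}$. For every configuration of distinct particles,
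\[
2^{-k}\le\sum_IL_I(\bb)\prod_{i\in I}Q_\bb(X_i).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first equality in \eqref{eq:minor} gives
\[
\E\sum_IL_I(\ba)^\beta\prod_{i\in I}h(X_i)^s=\frac{\rho_k(\ba)}{k!}\Big(\int h^s\Big)^k.
\]
Now use the subadditivity of $t\mapsto t^s$, the bound $t^s\le1+t^\beta$, and the estimate $\rho_k\le C^k$ of Lemma \ref{lem:rho}.

(ii) Let $N':=\lceil N/2\rceil$, and for $b$ in the bulk set
\[
\psi_b(z):=\Big(1+\frac{\bar b(z-b)}{N'}\Big)^{N'}e^{(|b|^2-|z|^2)/2}.
\]
Then $\psi_b(b)=1$. Since $|1+v|\le e^{\Re v+|v|^2/2}$ and $|b|^2\le N'/2$, we have $|\psi_b(z)|\le e^{-|z-b|^2/4}$. The matrix $(\psi_{b_l}(b_{l'}))$ thus has unit diagonal and off-diagonal absolute row sums at most $1/2$. Its determinant has modulus at least $2^{-k}$.

As $N'<N$, Lagrange interpolation gives $\psi_b(z)=\sum_iL_i(z)\psi_b(X_i)$. Apply the Cauchy--Binet formula, and bound $|\det(\psi_{b_l}(X_i))_{i\in I,\,l\le k}|$ by $\prod_{i\in I}Q_\bb(X_i)$.
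\end{proof}

\begin{lemma}[Holes]\label{lem:holes}
Let $m\ge C$ be an integer. The probability that each of $n$ given disjoint disks of radius $20\sqrt m$ in the bulk contains fewer than $m$ particles is at most $e^{-cnm^2}$.
\end{lemma}

\begin{proof}
Choose $2m$ points of $10\Z^2$ within distance $10\sqrt m$ of the center of each disk. Call these $k=2mn$ points $\bb$, and let $h(z):=\sum_le^{-|z-b_l|^2/8}$. Then $Q_\bb\le h$ everywhere, and $Q_\bb\le e^{-12m}h$ outside the disks. On the event in question, at least half of the particles of any $X_I$ lie outside the disks. By Lemma \ref{lem:lagrange}(ii),
\[
2^{-k}e^{6mk}\le\sum_IL_I(\bb)\prod_{i\in I}h(X_i).
\]
Since $\int h^s\le Ck$, Lemma \ref{lem:lagrange}(i) and Markov's inequality bound the probability by $C^ke^{-6smk}$.
\end{proof}

\begin{lemma}[Differences of the potential]\label{lem:moment}
Let $\bb$ be as in Lemma \ref{lem:lagrange}(ii). Suppose that $\ba$ and $\bb$ lie in a closed disk of radius $r\ge k$. Suppose also that, for some $\sigma\in(0,1]$ and all $l$, both $\prod_{l'\ne l}|a_l-a_{l'}|$ and $\prod_{l'\ne l}|b_l-b_{l'}|$ are at least $(\sigma r)^{k-1}$. Then
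\[
\E\exp\Big(s\sum_{l=1}^k\big(U(a_l)-U(b_l)\big)\Big)\le(Cr)^k(4/\sigma)^{2k^2}.
\]
In particular, for $b$ in the bulk and any $a$,
\begin{equation}\label{eq:onepoint}
\E\,e^{s(U(a)-U(b))}\le C(1+|a-b|).
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:minor} to express $L_I(\bb)$ in terms of $L_I(\ba)$. If no particle sits at one of the points $a_l,b_l$, Lemma \ref{lem:lagrange}(ii) becomes
\begin{equation}\label{eq:ratio}
e^{\sum_l(U(a_l)-U(b_l))}\le2^k\frac{V(\bb)}{V(\ba)}\sum_IL_I(\ba)\prod_{i\in I}h(X_i),
\end{equation}
where $h(z):=Q_\bb(z)\prod_l|z-a_l|/|z-b_l|$. We have $V(\bb)/V(\ba)\le(2/\sigma)^{k^2/2}$.

Given $z$, let $b_*$ be a nearest point of $\bb$, and put $d:=|z-b_*|$. Then $|z-b_l|\ge|b_*-b_l|/2$ and $|z-a_l|\le2r+d$ for all $l$. Hence
\[
\prod_l|z-b_l|\ge d(\sigma r/2)^{k-1},\qquad\prod_l|z-a_l|\le(2r)^ke^d,\qquad Q_\bb(z)\le Ce^{-d^2/8}.
\]
It follows that $\int h^s\le Ckr(4/\sigma)^k$, and Lemma \ref{lem:lagrange}(i) completes the proof.
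\end{proof}

\subsection{Regularity of the potential}
For $R^{1/2}\le M\le R$, let $\Flat(M)$ be the event that there is a number $u$ with the following two properties:
\begin{itemize}
\item $U\le u+M$ on $D(z_0,3R)$;
\item for each $z\in D(z_0,2R)$, the disk $D(z,\sqrt M)$ contains a point where $U\ge u-M$.
\end{itemize}

\begin{lemma}\label{lem:flatprob}
We have $\P(\Flat(M)^c)\le e^{-cM^2/\log R}$.
\end{lemma}

\begin{proof}
Let $k:=\lfloor c_1M/\log R\rfloor$ for a small constant $c_1$. Let $P$ consist of $k$ points of $10\Z^2$ nearest to the origin, so that $P\subset D(0,\sqrt M/4)$. Let $\kappa$ be the law of a uniform point of $P$ rotated by an independent uniform angle. Put $\bar U:=U*\kappa$ and $u:=\bar U(z_0)$.

For $a,b\in D(z_0,4R)$, apply Lemma \ref{lem:moment} to $a+e^{\ii\theta}P$ and $b+e^{\ii\theta}P$, with $r=5R$ and $\sigma=1/r$. Jensen's inequality in $\theta$ gives $\E e^{sk(\bar U(a)-\bar U(b))}\le e^{Ck^2\log R}$. Therefore, outside an event of probability at most $e^{Ck^2\log R-skM/2}\le e^{-cM^2/\log R}$,
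\[
\int_{D(z_0,4R)}e^{sk|\bar U-u|}\le\pi e^{skM/2}.
\]
By Jensen's inequality, the mean of $|\bar U-u|$ over each unit disk in $D(z_0,4R)$ is then at most $M/2$. This gives the second property directly, and the first by \eqref{eq:submean}.
\end{proof}

\begin{lemma}\label{lem:flat}
On $\Flat(M)$, the following hold for $z\in D(z_0,2R)$.
\begin{enumerate}
\item[(i)] The disk $D(z,2\sqrt M)$ contains at most $30M$ particles.
\item[(ii)] With sums taken over those particles,
\[
|G(z)|\le\sum\frac1{|z-X_i|}+C\sqrt M,\qquad|(f'/f)''(z)|\le\sum\frac2{|z-X_i|^3}+C.
\]
\item[(iii)] Every curve of diameter at least $\sqrt M$ through $z$ contains a point where $U\ge u-CM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r:=\sqrt M$, and choose $z'\in D(z,r)$ with $U(z')\ge u-M$. Apply Jensen's formula to $U+\frac12|\cdot-z'|^2$ on $D(z',6r)$. It bounds the number of particles in $D(z',3r)$ by $20M/\log2$, which proves (i).

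The function
\[
h(\zeta):=U(\zeta)-u+\tfrac12|\zeta-z|^2-\sum_{X_i\in D(z,2r)}\log\frac{|\zeta-X_i|}r
\]
is subharmonic in $\C$ and harmonic in $D(z,2r)$. It is at most $6M$ on $\partial D(z,3r)$, hence also inside, and $h(z')\ge-CM$. Harnack's inequality gives $|h|\le CM$ on $D(z,3r/2)$. The derivatives of $h$ of order $p\le3$ at $z$ are thus $O(M/r^p)$, and (ii) follows.

A curve as in (iii) meets every circle $|\zeta-z|=t$ with $t<r/2$. At the point of intersection,
\[
U-u\ge-CM+\sum\log\frac{\big|t-|X_i-z|\big|}{r}.
\]
By (i), the average of the right-hand side over $t\in(0,r/2)$ is at least $-CM$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:finite}(ii)}
By Lemma \ref{lem:flatprob}, we may work on $\Flat(R^{0.7})$. Suppose that $\Fast(z_0,R)$ occurs. Let $t_1$ and $t_2$ be the first times at which the fast curve reaches distance $R/3$ and $2R/3$ from $z_0$. By the Cauchy--Schwarz inequality, between these times $U$ drops by
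\[
\int_{t_1}^{t_2}|F|^2\,dt\ge\frac{(R/3)^2}{R^{4/3}}=\frac{R^{2/3}}9=:M_1.
\]
So there is a level $u_1$ with $U\ge u_1+M_1$ on the curve before time $t_1$, and $U\le u_1$ after time $t_2$.

Let $k:=\lfloor c_1M_1\rfloor$ with $c_1$ small. Let $A_1,\dots,A_k$ be the slots of $\{R/6\le|z-z_0|\le R/3\}$, and let $B_1,\dots,B_k$ be those of $\{2R/3\le|z-z_0|\le5R/6\}$. By Lemma \ref{lem:flat}(i), $D(z_0,R)$ contains at most $CR^2$ particles. Each slot therefore contains a circle about $z_0$ at distance at least $R^{-3}$ from all particles and from the edges of the slot. The curve crosses this circle, before time $t_1$ for $A_l$ and after time $t_2$ for $B_l$. By Lemma \ref{lem:flat}(ii), $U$ varies by at most $1$ on the disk of radius $R^{-5}$ about the crossing point. Consequently,
\[
\int_{\prod A_l}\int_{\prod B_l}e^{s\sum_l(U(a_l)-U(b_l))}\,d\bb\,d\ba\ge R^{-20k}e^{sk(M_1-2)}.
\]
By \eqref{eq:spread} and Lemma \ref{lem:moment} with $r=R$ and $\sigma=1/72$, the expectation of the left-hand side is at most $R^{Ck}e^{Ck^2}$. For small $c_1$, Markov's inequality bounds the probability by $e^{-cM_1^2}$. \qed

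\subsection{Parameters and bad events for long curves}\label{sec:bad}
Let $H\ge8$ be the absolute constant of Lemma \ref{lem:volume}, and let $K=K(\beta)$ be the constant of Lemma \ref{lem:cluster}. A small constant $\delta=\delta(\beta)$ will be chosen in Lemma \ref{lem:badprob}. Set
\begin{gather*}
M:=R^{0.6},\qquad\eps:=R^{-0.38},\qquad j:=\lfloor\delta\log R\rfloor,\qquad m:=4j,\qquad w:=20\sqrt m,\\
n_0:=\lfloor R/(3Hw)\rfloor,\qquad n:=\lceil n_0/6\rceil.
\end{gather*}
We single out three types of points $x\in\C$.
\begin{itemize}
\item $x$ is \emph{sparse} if $D(x,w)$ contains fewer than $m$ particles.
\item $x$ is \emph{clustered} if $D(x,3w)$ contains $m$ particles $X_I$ with $V(X_I/w)<e^{-Km^2}$.
\item $x$ is \emph{quiet} if it is neither sparse nor clustered, and each of the $j$ slots of $\{w/2\le|t-x|\le w\}$ contains a set of area at least $R^{-0.67}$ on which $|G|\le3\eps$.
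\end{itemize}
A \emph{chain} is a sequence $x_1,\dots,x_n\in\Z^2\cap D(z_0,R)$ such that
\begin{equation}\label{eq:chain}
|x_\nu-x_\mu|\ge(H|\nu-\mu|-1)w\qquad\text{for }\nu\ne\mu.
\end{equation}
The bad events $\mathcal E_1$, $\mathcal E_2$, $\mathcal E_3$ are that some chain consists entirely of sparse, clustered, or quiet points, respectively.

\subsection{There is no long curve off the bad events}

\begin{lemma}\label{lem:force}
We have $\Long(z_0,R)\cap\Flat(M)\subset\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3$.
\end{lemma}

\begin{proof}
Take an arc of a gradient curve that lies in $\{1\le|z-z_0|\le R\}$ and joins the two boundary circles. Remove its final piece of diameter $\sqrt M$, in the direction of the flow, and call the rest $\gamma$. The potential decreases along the flow, so Lemma \ref{lem:flat}(iii) gives $u-CM\le U\le u+M$ on $\gamma$. Thus $\int_\gamma|G|\,|dz|\le CM$.

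The arc $\gamma$ crosses $n_0$ consecutive annuli of width $Hw$ inside $\{R/3\le|z-z_0|\le2R/3\}$. For each of them, choose $x\in\Z^2$ within distance $1$ of a point of $\gamma$ on the middle circle. These points satisfy \eqref{eq:chain}, as does every subsequence of them. At least half of them satisfy
\begin{equation}\label{eq:slow}
\int_{\gamma\cap D(x,2w)}|G|\,|dz|\le CM/n_0\le R^{-0.39}.
\end{equation}
It suffices to show that such an $x$ is quiet if it is neither sparse nor clustered.

Any $m$ particles of $D(x,3w)$ lying in a disk of diameter $e^{-3K}w$ would make $x$ clustered. Hence $D(x,3w)$ contains at most $Cm$ particles. Write $g:=f'/f$. By Lemma \ref{lem:flat}(i) and (ii),
\begin{equation}\label{eq:second}
|g''(z)|\le CmR^{0.3}+CM\le CM
\end{equation}
at every $z\in D(x,2w)$ whose distance from the particles is at least $R^{-0.1}$.

Call $r\in[w/2,w]$ \emph{good} if the circle $\partial D(x,r)$ stays at distance at least $2R^{-0.1}$ from the particles and contains a point $t\in\gamma$ with $|G(t)|\le\eps$. The arc $\gamma$ meets all of these circles. By \eqref{eq:slow}, the radii that are not good have measure at most $R^{-0.01}+CmR^{-0.1}$. Each slot has width $10/\sqrt j$, so at least half of its radii are good.

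Fix a good $r$ and a corresponding point $t$, and put $d:=R^{-1/3}$. By \eqref{eq:slow}, some $t'\in\gamma$ satisfies $d/2\le|t'-t|\le d$ and $|G(t')|\le2R^{-0.39}/d$. By \eqref{eq:second}, for $|z-t|\le d$ we have
\begin{equation}\label{eq:taylor}
G(z)=G(t)+g'(t)(z-t)-\overline{(z-t)}+O(M|z-t|^2).
\end{equation}
Taking $z=t'$ gives
\[
|g'(t)|+1\le2+C\big(R^{-0.39}d^{-2}+\eps d^{-1}+Md\big)\le R^{0.28}.
\]
A second use of \eqref{eq:taylor} shows that $|G|\le3\eps$ on $D(t,R^{-0.66})$. So every good circle contains an arc of length $R^{-0.66}$ on which $|G|\le3\eps$. Integrating over the good radii of a slot gives area at least $5R^{-0.66}/\sqrt j\ge R^{-0.67}$.
\end{proof}

\subsection{The bad events are unlikely}

\begin{lemma}\label{lem:badprob}
If $\delta$ is small enough, then $\P(\mathcal E_1\cup\mathcal E_2\cup\mathcal E_3)\le e^{-cR(\log R)^{3/2}}$.
\end{lemma}

\begin{proof}
There are at most $R^{3n}$ chains, and $n\ge cR/\sqrt{\log R}$. It therefore suffices to bound by $e^{-cnj^2}$ the probability that all points of a fixed chain have a given type. For sparse points this is Lemma \ref{lem:holes}, and for clustered points it is Lemma \ref{lem:cluster}.

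For quiet points, fix $t=(t_{\nu,l})$ with $t_{\nu,l}$ in the $l$th slot around $x_\nu$. Let $\mathcal Q_t$ be the event that $|G(t_{\nu,l})|\le3\eps$ for all $\nu$ and $l$, and that each $D(x_\nu,w)$ contains $m$ particles $X_I$ with $V(X_I/w)\ge e^{-Km^2}$.

On $\mathcal Q_t$, some $mn$-tuple of particles lies in the set described in Lemma \ref{lem:volume}, with $\eta=3\eps$. The numbers $c_{\nu,l}$ there are determined by the other particles. Lemmas \ref{lem:tuples} and \ref{lem:volume} give
\[
\P(\mathcal Q_t)\le(Cw^2)^{mn}\big[w^{2m}e^{Cj^2}(3w\eps)^{2j}\big]^n\le\big[e^{Cj^2}R^{-0.76j}\big]^n.
\]
If all points of the chain are quiet, then $\mathcal Q_t$ occurs for a set of $t$ of measure at least $R^{-0.67jn}$. Each slot has area at most $\pi w^2$. By Fubini's theorem and Markov's inequality, the probability that all points are quiet is at most
\[
\big[e^{C_1j^2}R^{-0.09j}\big]^n,
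\]
where $C_1$ does not depend on $\delta$. Choose $\delta\le0.04/C_1$. The last quantity is then at most $R^{-0.05jn}\le e^{-cnj^2}$.
\end{proof}

Lemmas \ref{lem:flatprob}, \ref{lem:force} and \ref{lem:badprob} together prove the upper bound in Theorem \ref{thm:finite}(i).

\section{Proof of the lower bounds}\label{sec:lower}

We alter a typical configuration so that the potential has a long, gently sloping ridge. The parameters of Subsection \ref{sec:bad} are no longer in force. Put $o:=z_0-3R$, write $z=o+x+\ii y$, and let
\[
Q:=\{R\le x\le7R,\ |y|\le\tfrac12\}.
\]
For an integer $q\ge0$, let $\Ridge_q$ be the event that no particle is at distance less than $1$ from $Q$ and that
\begin{equation}\label{eq:ridge}
\frac{1+q}{40R}\le\Re F\le\frac12\ \text{ on }Q,\qquad\pm\Im F\ge\frac12\ \text{ on }Q\cap\{y=\pm\tfrac12\}.
\end{equation}
On this event, the backward flow from any point of $Q$ stays in $Q$ until it reaches the side $x=R$. In particular, $\Ridge_0\subset\Long(z_0,R)$. The next proposition thus completes the proof of Theorem \ref{thm:finite}.

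\begin{proposition}\label{prop:ridge}
For $0\le q\le R^{2/3}$, we have $\P(\Ridge_q)\ge e^{-CR(\log R)^{3/2}-Cq^2}$.
\end{proposition}

\subsection{A typical event}
Let $D:=D(o,40R)$ and $u:=U(o)$. There is a constant $p=p(\beta)>0$ such that, with probability at least $9/10$,
\begin{equation}\label{eq:typ}
\begin{aligned}
|f(z)|_*&\le R^pe^u&&\text{for all }z\in D,\\
|f(z)|_*&\ge R^{-p}e^u&&\text{for all }z\in D\text{ with }\min_i|z-X_i|\ge R^{-2}.
\end{aligned}
\end{equation}
The first line follows from \eqref{eq:submean}, \eqref{eq:onepoint} and Markov's inequality. For the second, \eqref{eq:ratio} with $k=1$ shows that every such $z$ satisfies
\[
e^{u-U(z)}\le2R^2\sum_i|L_i(o)|\,|X_i-o|\,e^{-\dist(X_i,D)^2/4}.
\]
The right-hand side does not depend on $z$, and its $s$th moment is at most $R^C$ by Lemma \ref{lem:lagrange}(i).

Now set
\begin{gather*}
p_1:=p+10,\qquad w:=\sqrt{8p_1\log R},\qquad\tau:=\frac{p_1\log R}{50R^2},\\
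\Omega:=\{|x|<20R,\ |y|<w\}.
\end{gather*}
For $1\le l\le q$, let $a_l:=o+30R+lR/q$ and $b_l:=o-30R-lR/q$. Let $\mathcal T$ be the event that \eqref{eq:typ} holds and that
\begin{itemize}
\item $D$ contains at most $R^3$ particles, and $\Omega$ contains at most $CRw$;
\item no particle is within distance $2R^{-2}$ of $\partial\Omega\cup\{a_1,\dots,a_q\}$;
\item each disk $D(b_l,R^{1/4})$ contains a particle.
\end{itemize}
Lemmas \ref{lem:rho} and \ref{lem:holes} give $\P(\mathcal T)\ge1/2$. For the rest of the construction we fix $X\in\mathcal T$, and we denote the particles in $\Omega$ by $x_1,\dots,x_k$.

\subsection{Building the ridge by interpolation}
For $\alpha\in\C$ with $1\le|\alpha|R^{-2p_1}e^{-u}\le2$, let
\[
g(z):=\alpha\exp\Big(\bar o(z-o)+\frac{|o|^2}2+\frac{1-\tau}2(z-o)^2\Big).
\]
Then $|g(z)|_*=|\alpha|e^{-\tau x^2/2-(2-\tau)y^2/2}$. By \eqref{eq:typ} and the choice of $\tau$ and $w$,
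\begin{equation}\label{eq:heights}
\begin{aligned}
|f/g|&\le R^{-10}&&\text{on }Q':=\{|x|\le8R,\ |y|\le3\},\\
|g/f|&\le R^{-10}&&\text{within distance }R^{-2}\text{ of }\partial\Omega,\\
R^{-C}e^u\le|g|_*&\le R^Ce^u&&\text{on }\Omega.
\end{aligned}
\end{equation}
Define
\[
h(z):=\sum_{i=1}^k\frac{g(x_i)}{f'(x_i)(z-x_i)},\qquad\tilde f:=f\cdot(1+h).
\]
Then $\tilde f$ is monic of degree $N$, it vanishes at the particles outside $\Omega$, and $\tilde f(x_i)=g(x_i)$.

Integrate $g(t)/(f(t)(t-z))$ around the rectangle obtained by moving the sides of $\Omega$ by $R^{-2}/2$. We move them outward if $z\in\Omega$ and inward otherwise. The residue theorem and \eqref{eq:heights} give
\begin{equation}\label{eq:h}
h=g/f+O(R^{-7})\ \text{ in }\Omega,\qquad h=O(R^{-7})\ \text{ outside }\Omega.
\end{equation}
Thus the remaining $k$ zeros $y_1,\dots,y_k$ of $\tilde f$ lie in $\Omega$. Moreover, $\tilde f/g=1+O(R^{-10})$ on $Q'$. In particular $k\ge1$, and $\tilde f$ has no zeros in $Q'$. By Cauchy's estimate,
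\begin{equation}\label{eq:newforce}
-\nabla U_{\tilde f}=\tau x+\ii(2-\tau)y+O(R^{-10})\qquad\text{on }Q.
\end{equation}
Let $\tilde X$ be the configuration of zeros of $\tilde f$.

\begin{lemma}\label{lem:energy}
For some choice of $\alpha$, we have $W(\tilde X)\ge e^{-CRw\log R}\,W(X)$.
\end{lemma}

\begin{proof}
Expanding both sides shows that
\begin{equation}\label{eq:energy}
\left(\frac{W(\tilde X)}{W(X)}\right)^{2/\beta}=\prod_{i=1}^k\frac{|\tilde f'(y_i)|_*\,|f(y_i)|_*}{|f'(x_i)|_*\,|\tilde f(x_i)|_*}.
\end{equation}
Both factors in the denominator are at most $R^Ce^u$, by \eqref{eq:typ} and \eqref{eq:heights}. No $y_i$ is a zero of $f$, so $h(y_i)=-1$. Then \eqref{eq:h} gives $|f(y_i)|_*\ge|g(y_i)|_*/2\ge R^{-C}e^u$.

It remains to control $\tilde f'(y_i)=-f(y_i)\varphi(y_i)$, where $\varphi:=h'/h$. Write $h=\alpha h_1$, so that $h_1$ and $\varphi$ do not depend on $\alpha$. The points $y_i$ are the solutions of $\alpha=-1/h_1(z)$. Under this change of variables, the measure $d^2\alpha/|\alpha|^2$ pulls back to $|\varphi(z)|^2d^2z$. Integrating over the allowed values of $\alpha$, we obtain
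\[
\int\sum_{i=1}^k\log^+\frac1{|\varphi(y_i)|}\,\frac{d^2\alpha}{|\alpha|^2}\le\int_\Omega|\varphi|^2\log^+\frac1{|\varphi|}\le|\Omega|.
\]
The allowed values have total mass $2\pi\log2>1$. Hence $\prod_i|\varphi(y_i)|\ge e^{-|\Omega|}$ for some $\alpha$. Since $k$ and $|\Omega|$ are at most $CRw$, the lemma follows from \eqref{eq:energy}.
\end{proof}

\subsection{The proof of Proposition \ref{prop:ridge}}
To tilt the ridge, choose a particle in each $D(b_l,R^{1/4})$ and move it to $a_l$. Call the resulting configuration $\hat X$.

By \eqref{eq:typ} and \eqref{eq:h}, we have $|\tilde f(a_l)|_*\ge R^{-C}e^u$, and $|\tilde f'|_*\le R^Ce^u$ at the chosen particles. Both the chosen particles and the points $a_l$ satisfy \eqref{eq:spread} with $d=R$. All of them lie in $D$. Applying \eqref{eq:minor} to $\tilde X$ therefore gives
\[
W(\hat X)\ge e^{-Cq^2-Cq\log R}\,W(\tilde X).
\]

On $Q$, adding a particle at $a_l$ increases $\Re F$ by at least $1/(31R)$. Removing a particle near $b_l$ also increases $\Re F$. Each of these operations changes $F$ by $O(1/R)$, so the total change is $O(R^{-1/3})$. Combining this with \eqref{eq:newforce}, we see that $\hat X\in\Ridge_q$.

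The same is true if each relocated particle is displaced by less than $R^{-10}$, because this changes $F$ on $Q$ by only $O(R^{-8})$. We have relocated at most $CRw+q\le CRw$ particles, all within $D$. Lemma \ref{lem:surgery} now yields
\[
\tfrac12\le\P(\mathcal T)\le e^{CRw\log R+Cq^2}\,\P(\Ridge_q).\qed
\]

\section{Proof of the infinite-volume results}\label{sec:infinite}

\subsection{The limiting force}
By \eqref{eq:submean} and \eqref{eq:onepoint}, the supremum of $|f/f(0)|$ on any fixed disk has an $s$th moment bounded uniformly in $N$. By Montel's theorem, the functions $f/f(0)$ are tight in the topology of locally uniform convergence. Pass to a subsequence of the sequence defining $\Lambda$ along which they converge in law.

From now on $f$ denotes the limit, a random entire function with $f(0)=1$. We define $U$, $G$ and $F$ from it as in \eqref{eq:defs}. By Hurwitz's theorem, we may take $\Lambda$ to be the zero set of $f$. The zeros are simple, because a disk of radius $r$ contains two particles with probability at most $Cr^4$ by Lemma \ref{lem:rho}.

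We check that $F$ is given by \eqref{eq:force}. Applying \eqref{eq:onepoint} in both directions and passing to the limit, we get $\E|U(z)|\le C\log(2+|z|)$. Hence $\int|U|(1+|z|)^{-5/2}<\infty$ almost surely, and so $\int_{D(0,r)}|U|=O(r^{5/2})$.

Let $K_r(v):=\chi(|v|/r)/v$. Then $\int K_r=0$ and $\bar\partial K_r=\pi(\delta_0-\kappa_r)$, where $\kappa_r=r^{-2}\kappa_1(\cdot/r)$ is smooth and compactly supported. Convolving $K_r$ with $\bar\partial G=\pi\sum_\lambda\delta_\lambda-1$ gives
\[
\sum_{\lambda\in\Lambda}K_r(z-\lambda)=G(z)-2(\partial\kappa_r*U)(z)=G(z)+O(r^{-1/2}),
\]
locally uniformly in $z$. Taking conjugates and changing signs proves \eqref{eq:force}.

The events $\Long(z_0,R)$ and $\Fast(z_0,R)$ are open in the space of entire functions with $f(0)=1$. Indeed, each is witnessed by a compact arc that avoids the zeros, and solutions of $\dot z=F(z)$ depend continuously on $F$. The event $\Ridge_q$ is closed. By the portmanteau theorem, the upper bounds of Theorem \ref{thm:finite} and the lower bound of Proposition \ref{prop:ridge} hold for $\Lambda$, for every $z_0\in\C$.

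\subsection{The proof of Theorem \ref{thm:partition}}
Almost surely, for every $z\in\Z^2$, the event $\Long(z,R)$ fails for some $R$. Thus all gradient curves are bounded, uniformly over those meeting a given bounded set. In particular, all basins are bounded.

Near $\lambda\in\Lambda$ we have
\begin{equation}\label{eq:capture}
\frac d{dt}|z-\lambda|^2=-2+O(|z-\lambda|).
\end{equation}
It follows that the basins are open and connected, that a forward curve with finite lifetime ends at a point of $\Lambda$, and that backward curves exist for all time.

Off $\Lambda$ we have $\operatorname{div}F=2$. By Liouville's theorem, the time-$t$ map multiplies areas by $e^{2t}$. Hence
\begin{equation}\label{eq:liouville}
\big|\{z:\text{the curve from }z\text{ exists and lies in }\overline{D(z_0,R)}\text{ at time }t\}\big|\le\pi R^2e^{-2t}.
\end{equation}
Letting $t\to\infty$ shows that almost every point has finite lifetime, and so belongs to a basin.

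The time-$t$ map sends the points of $\mathcal B(\lambda)$ with lifetime greater than $t$ bijectively onto $\mathcal B(\lambda)\setminus\{\lambda\}$. The remaining points of the basin therefore have area $(1-e^{-2t})|\mathcal B(\lambda)|$. By \eqref{eq:capture}, this area is $2\pi t(1+o(1))$ as $t\to0$. Thus $|\mathcal B(\lambda)|=\pi$. \qed

\subsection{The proof of Theorem \ref{thm:diam}}
Suppose that $\mathcal B(\lambda)$ meets $D(z_0,1)$ and has diameter greater than $R$. If $\Long(z_0,R/4)$ fails, then $|\lambda-z_0|\le R/4$. Some point of the basin is farther than $R/2$ from $\lambda$. Its gradient curve witnesses $\Long(z,R/4)$ for a point $z\in\Z^2$ with $|z-\lambda|<1$. A union bound over $O(R^2)$ events gives the upper bound.

Let $S_0\subset D(z_0,1)$ be the axis-parallel unit square centered at $z_0$. On $\Ridge_0$, the backward curve from every point of $S_0$ travels farther than $R$. Since $\P(\xi\in S_0)=1/\pi$, Proposition \ref{prop:ridge} gives the lower bound. \qed

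\subsection{The proof of Theorem \ref{thm:sink}}
Suppose that $\Fast(z_0,R)$ fails. If $z\in D(z_0,1)$ and $|z-T(z)|>R+1$, then the curve from $z$ still exists and lies in $\overline{D(z_0,R)}$ at time $R^{4/3}$. By \eqref{eq:liouville},
\[
\P(|\xi-T(\xi)|>R+1)\le\P(\Fast(z_0,R))+R^2e^{-2R^{4/3}}.
\]
This proves the upper bound.

For the lower bound, let $S_1:=S_0+3R\subset Q$ and $S':=\{z\in S_1:|z-T(z)|\le R\}$. The upper bound, applied at $z_0+3R$, shows that $\P(|S'|<1/2)\le Ce^{-cR^{4/3}}$. Take $q:=\lfloor c_1R^{2/3}\rfloor$. If $c_1$ is small enough, Proposition \ref{prop:ridge} gives
\[
\P\big(\Ridge_q\cap\{|S'|\ge1/2\}\big)\ge\tfrac12\P(\Ridge_q)\ge e^{-CR^{4/3}}.
\]

On this event, run the flow backward from a point of $S'$. By \eqref{eq:ridge}, the curve stays in $Q$ and its $x$-coordinate decreases at a speed between $q/(40R)$ and $1/2$. It therefore lies in $S_0$ at some integer time not exceeding $t_*:=CR^{4/3}$. A subset of $S'$ of area at least $1/(2t_*)$ does so at one and the same time.

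The image of this subset lies in $S_0$ and has area at least $e^{-2t_*}/(2t_*)$. Its sinks are within distance $R$ of $S_1$, hence farther than $R$ from $S_0$. Multiplying the probability by this area gives the lower bound. \qed

\appendix
\section{Auxiliary estimates}\label{sec:app}

As a function of any one particle, $W$ has the form $e^{\beta U_g}$ for a polynomial $g$. Hence \eqref{eq:submean} applies in each variable separately. Bounds on $\rho_k$ for fixed $k$ are due to Thoma \cite{Th}. We include a proof because we need the dependence on $k$.

\begin{lemma}\label{lem:rho}
For all $N$ and $k$, we have $\rho_k\le C^k$ on $\C^k$.
\end{lemma}

\begin{proof}
The ratio $\rho_k(x_1,\dots,x_k)/\rho_{k-1}(x_1,\dots,x_{k-1})$ is the one-point function $\rho(x_k)$ of a gas with fixed charges at $x_1,\dots,x_{k-1}$. It suffices to bound $\rho$ by a constant depending only on $\beta$. Clearly $\sup\rho<\infty$.

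Up to normalization, $\rho(x)$ is the integral of the weight over the positions $Y$ of the other free particles. Fix an integer $n_1$ with $e^{2\beta}2^{-\beta n_1}\le1/2$.

Suppose that $Y$ has at least $n_1$ points in $D(x,1)$. By Jensen's formula and the convexity of the exponential, the weight at $x$ is at most $e^{2\beta}2^{-\beta n_1}$ times its mean over $\partial D(x,2)$. Such $Y$ contribute at most $\frac12\sup\rho$.

For the remaining $Y$, use \eqref{eq:submean} with $r=1$. Their contribution is at most $e^{\beta/2}/\pi$ times the expected number of free particles in $D(x,1)$ on the event that this number is at most $n_1$. Thus $\sup\rho\le\frac12\sup\rho+e^{\beta/2}n_1/\pi$.
\end{proof}

\begin{lemma}\label{lem:tuples}
Let $D_1,\dots,D_k$ be disks of radius $w\ge1$. For $Y\in\C^{N-k}$, let $S(Y)\subset\prod_iD_i$ depend measurably and symmetrically on $Y$. The expected number of ordered $k$-tuples $I$ of distinct indices with $X_I\in S(X_{I^c})$ is at most $(Cw^2)^k\sup_Y|S(Y)|$.
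\end{lemma}

\begin{proof}
Let $D_i^+$ be the disk of radius $w+1$ concentric with $D_i$. By \eqref{eq:submean}, $W(x,Y)\le C^k\int_{\prod D_i^+}W(y,Y)\,dy$ for $x\in S(Y)$. Integrating over $x\in S(Y)$ and over $Y$ bounds the expectation by $C^k\sup_Y|S(Y)|\int_{\prod D_i^+}\rho_k$. Now apply Lemma \ref{lem:rho}.
\end{proof}

\begin{lemma}\label{lem:cluster}
There is a constant $K=K(\beta)$ with the following property. Let $m\ge2$ and $w=20\sqrt m$, and fix $n$ disjoint disks of radius $3w$. The probability that each of them contains $m$ particles $X_I$ with $V(X_I/w)<e^{-Km^2}$ is at most $e^{-nm^2}$.
\end{lemma}

\begin{proof}
Write $x=(x^1,\dots,x^n)$ with $x^\nu\in\C^m$, and put $k:=mn$. Let $y$ be obtained from $x$ by adding independent uniform points of $\partial D(0,w)$ to its $k$ coordinates.

On replacing $x$ by $y$ and averaging, no logarithmic term of $\beta^{-1}\log W$ decreases, and the quadratic terms lose $kw^2/2$ in total. For two coordinates in the same block, the mean of $\log|y_i-y_l|$ is at least $\log w$. By Jensen's inequality,
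\[
W(x,Y)\le e^{\beta kw^2/2}\prod_\nu V(x^\nu/w)^\beta\cdot\E_yW(y,Y).
\]
Integrate over $Y$ and use Lemma \ref{lem:rho}. The expected number of $k$-tuples of the kind described is then at most $[(Cw^2)^me^{200\beta m^2-\beta Km^2}]^n$. Take $K$ large.
\end{proof}

\begin{lemma}\label{lem:surgery}
Let $D$ be a disk of radius $40R$, let $k_0\ge1$, and let $\mathcal T$ and $\mathcal G$ be events. Suppose that every $X\in\mathcal T$ has at most $R^3$ particles in $D$. Suppose also that for every $X\in\mathcal T$ there are a set $I$ of at most $k_0$ indices, with $X_I\in D^I$, and positions $y\in\C^I$ such that
\begin{itemize}
\item $W(X^{I\to y})\ge e^{-\Theta}W(X)$;
\item $y'\in D^I$ and $X^{I\to y'}\in\mathcal G$ whenever $\max_i|y_i'-y_i|<R^{-10}$.
\end{itemize}
Then $\P(\mathcal T)\le e^\Theta R^{Ck_0}\P(\mathcal G)$.
\end{lemma}

\begin{proof}
Let $\mathcal G'$ be the part of $\mathcal G$ on which $D$ contains at most $R^3$ particles. Applying \eqref{eq:submean} with $r=R^{-10}$ in each relocated variable gives
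\[
\mathbf 1_{\mathcal T}(X)W(X)\le e^\Theta R^{21k_0}\sum_{\#I\le k_0}\mathbf 1_{\{X_I\in D^I\}}\int_{D^I}(\mathbf 1_{\mathcal G'}W)(X^{I\to y'})\,dy'.
\]
Integrate over $X$. The variables $X_I$ contribute a factor of at most $|D|^{k_0}$. A configuration in $\mathcal G'$ has at most $(R^3+1)^{k_0}$ sets of at most $k_0$ particles in $D$.
\end{proof}

The last lemma is deterministic. Its proof perturbs the particles of each disk in a way that acts linearly on the force at the nearby test points and is almost invisible from the other disks.

\begin{lemma}\label{lem:volume}
There is an absolute constant $H\ge8$ with the following property. Let $j\ge1$, $m=4j$ and $w,\eta,K>0$, and let $x_1,\dots,x_n$ satisfy \eqref{eq:chain}. For $l\le j$, let $t_{\nu,l}$ lie in the $l$th of the $j$ slots of $\{w/2\le|t-x_\nu|\le w\}$, and let $c_{\nu,l}\in\C$. Consider the set $S$ of all $(z^1,\dots,z^n)\in\prod_\nu D(x_\nu,w)^m$ such that $V(z^\nu/w)\ge e^{-Km^2}$ for all $\nu$ and
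\[
\Big|\sum_{\mu=1}^n\sum_{i=1}^m\frac1{t_{\nu,l}-z^\mu_i}-c_{\nu,l}\Big|\le\eta\qquad\text{for all }\nu,l.
\]
Then $|S|\le[w^{2m}e^{C_Kj^2}(w\eta)^{2j}]^n$, where $C_K$ depends only on $K$.
\end{lemma}

\begin{proof}
Put $v_{\nu,l}:=(t_{\nu,l}-x_\nu)/w$, and define
\[
P_\nu(v):=\prod_{i=1}^m\Big(v-\frac{z^\nu_i-x_\nu}w\Big),\qquad\omega_\nu(v):=\prod_{l=1}^j(v-v_{\nu,l}).
\]
The map from the roots of $P_\nu$ to its coefficients is at most $m!$-to-one. Its real Jacobian is $V(z^\nu/w)^2\ge e^{-2Km^2}$. It therefore suffices to bound the volume of the set of coefficients by $[e^{Cj^2}(w\eta)^{2j}]^n$.

\emph{Step 1: coordinates.} Division by $\omega_\nu$ gives a unique representation
\[
P_\nu=\omega_\nu\,(A_\nu+E_\nu)+B_\nu,
\]
where $\deg E_\nu<j$, $\deg B_\nu<j$, and $A_\nu$ is monic of degree $3j$ with no terms of degree below $j$. Passing to the coefficients of $(A_\nu,E_\nu,B_\nu)$ is a unit triangular affine change of variables, so it preserves volume. Cauchy's estimate on $|v|=2$ bounds all these coefficients by $C^j$.

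The pairs $(A_\nu,B_\nu)$ have $3j$ free coefficients each, so they range over a set of volume at most $e^{Cnj^2}$. It remains to show that, once they are fixed, each coefficient of each $E_\nu$ is confined to a disk of radius $C^jw\eta$.

\emph{Step 2: two points of one fiber.} Let $(P_\nu)$ and $(\tilde P_\nu)$ come from $S$ and have the same $A_\nu$ and $B_\nu$. Write $P_\mu-\tilde P_\mu=\omega_\mu Y_\mu$, where $\deg Y_\mu<j$. Let $\|\cdot\|$ denote the sum of the moduli of the coefficients, and choose $\nu$ with $\|Y_\nu\|$ maximal. Set
\[
\Phi_\mu:=\frac{P_\mu'}{P_\mu}-\frac{\tilde P_\mu'}{\tilde P_\mu}=\frac{(\omega_\mu Y_\mu)'-\omega_\mu Y_\mu P_\mu'/P_\mu}{\tilde P_\mu}.
\]
The definition of $S$ gives
\begin{equation}\label{eq:constraint}
\Big|\sum_\mu\Phi_\mu\Big(\frac{t_{\nu,l}-x_\mu}w\Big)\Big|\le2w\eta,\qquad1\le l\le j.
\end{equation}

The term $\mu=\nu$ equals $(\omega_\nu'Y_\nu/\tilde P_\nu)(v_{\nu,l})$. Here $|\tilde P_\nu(v_{\nu,l})|\le2^m$, and $|\omega_\nu'(v_{\nu,l})|\ge24^{-j}$ by \eqref{eq:spread}. Lagrange interpolation gives $\|Y_\nu\|\le j\,48^j\max_l|Y_\nu(v_{\nu,l})|$. Hence, for some $l$, this term has modulus at least $C_0^{-j}\|Y_\nu\|$, where $C_0\ge2$ is absolute.

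For $\mu\ne\nu$, the argument $v$ of $\Phi_\mu$ in \eqref{eq:constraint} satisfies $|v|\ge H|\nu-\mu|/2\ge2$. Thus $|\tilde P_\mu(v)|\ge(|v|/2)^{4j}$ and $|P_\mu'(v)/P_\mu(v)|\le m$. Also, $\omega_\mu Y_\mu$ has degree less than $2j$ and norm at most $2^j\|Y_\nu\|$. After increasing $C_0$, we get
\[
|\Phi_\mu(v)|\le C_0^j|v|^{-2j}\|Y_\nu\|.
\]
Take $H:=6C_0$. The terms with $\mu\ne\nu$ then sum to at most
\[
4C_0^j(3C_0)^{-2j}\|Y_\nu\|\le\tfrac12C_0^{-j}\|Y_\nu\|.
\]
By \eqref{eq:constraint}, $\max_\mu\|Y_\mu\|=\|Y_\nu\|\le4C_0^jw\eta$, as required.
\end{proof}

\end{document}
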